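\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\bS}{\mathbb S}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}
\newcommand{\dg}{\dot{\mathfrak g}}
\newcommand{\U}{\mathcal U}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\cs}{\mathscr C}
\newcommand{\walg}{\mathscr W}
\newcommand{\ep}{\epsilon}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}
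\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}
\title[The Brylinski filtration, cosets and instantons]
{The affine Brylinski filtration, coset algebras and instantons on $\C^2/\Z_k$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Affine Lie algebras, coset vertex algebras, Whittaker vectors, Uhlenbeck spaces}

\begin{abstract}
At level one, the affine Brylinski filtration is governed by a $\walg$-algebra, which also computes the instanton partition function of $\C^2$. We consider an arbitrary level $k$ and an arbitrary simple group $G$. The weight spaces of a level $k$ integrable representation deform into irreducible modules of the diagonal coset vertex algebra, and the top step of the Brylinski filtration singles out a Whittaker vector. We prove that its norm is the equivariant volume of the moduli space of $G$-instantons on $\C^2/\Z_k$, for all holonomies. This is the AGT relation for pure gauge theory on $\C^2/\Z_k$, predicted by Belavin--Feigin and Nishioka--Tachikawa. We deduce a closed formula for the volumes, convergence of the instanton series, and a factorization over resolutions of $\C^2/\Z_k$.
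\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a simply connected simple complex group, and let $\g$ be the affine Lie algebra dual to the untwisted affinization of $\Lie G$. Let $L(\lambda)$ be an integrable highest weight $\g$-module of level $k\geq 1$. To each dominant weight $\mu$ of $L(\lambda)$, Braverman and Finkelberg \cite{BF} attached an Uhlenbeck space $\U^\lambda_\mu$ of $G$-instantons on $\C^2/\Z_k$. They proposed that its geometry is encoded in $L(\lambda)_\mu$, equipped with an affine version of Brylinski's filtration \cite{Bry}. The correct filtration was found by Slofstra \cite{Sl}.

For $k=1$ and $G$ simply-laced, the principal $\walg$-algebra controls both sides. Govindarajan, Sharma and Viswanath \cite{GSV1,GSV2} showed that the dominant weight spaces of $L(\Lambda_0)$ form an irreducible Verma module, whose Poincar\'e--Birkhoff--Witt (PBW) basis is compatible with the filtration. The top step in degree $n$ is represented by the $n$th power of the $(-1)$-mode of the highest generator. Braverman, Finkelberg and Nakajima \cite{BFN}, after \cite{MO,SV} in type $A$, proved the AGT relation \cite{AGT}: the equivariant volume of the Uhlenbeck space is the norm of a Whittaker vector in a generic Verma module. Up to normalization, this norm is the diagonal entry of the inverse Gram matrix at that same monomial.

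For $k\geq 2$, Belavin and Feigin \cite{BeFe} and Nishioka and Tachikawa \cite{NT} predicted that the $\walg$-algebra should be replaced by a diagonal coset with one factor of level $k$. The prediction was tested in \cite{BeFe,Ito,Wy,ABT}, and closely related statements were proved for $SL_2$ and $k=2$ in \cite{HJ,Oh}. For $k\geq 3$ we know of no proof for any group, nor of a general definition of the Whittaker vector.

Here we define this vector and prove the relation for every $G$, every $k$ and all $\lambda,\mu$ (Theorem~\ref{thm:main}). We also show that the coset modules in question are irreducible, and that the vector is dual to the top step of the Brylinski filtration (Theorem~\ref{thm:coset}). Our theorem concerns partition functions: unlike \cite{BFN}, we do not construct an action on intersection cohomology.

The proof compares poles and residues. This strategy was used for the Virasoro algebra in \cite{FL,HJS}, and the residues for $SL_N$ on $\C^2$ were computed in \cite{SB}. Those works rely on sums over partitions, which are not available for general $G$. We replace them by a local product theorem for Uhlenbeck spaces (Proposition~\ref{prop:local}). On the algebraic side, the dynamical Weyl group symmetry of \cite{EV} reduces every residue to a rank one calculation. The Whittaker vector is obtained by decomposing a tensor product, as in \cite{BFT} for $SL_2$ and $k=1$. In finite type, the relevant multiplicity spaces were related to the affine Grassmannian by Ginzburg and Riche \cite{GR}.

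Section~\ref{sec:notn} fixes notation and states the results. Section~\ref{sec:geom} determines the poles of the equivariant volumes. Section~\ref{sec:coset} proves Theorem~\ref{thm:coset}. Section~\ref{sec:norms} determines the poles of the norms and proves the main theorem and its corollaries.

\section{Notation and preliminaries}\label{sec:notn}
\subsection{}
Fix a maximal torus $T\subset G$ with Lie algebra $\mathfrak t$. Normalize the invariant form on $\mathfrak t$ so that short coroots have squared length $2$. Write $\g=\n^-\oplus\h\oplus\n^+$ and $\mathfrak b=\h\oplus\n^+$. Let $e_i,f_i$ be the Chevalley generators of $\g$, $\alpha_i$ its simple roots, $Q\supset Q_+$ its root lattice and positive cone, $W$ its Weyl group and $\rho$ its Weyl vector. Let $\delta$ be the null root and put $h=\hgt\delta$.

We have $\h^*=\mathfrak t\oplus\C\Lambda_0\oplus\C\delta$, and $\bar\xi\in\mathfrak t$ denotes the classical part of $\xi\in\h^*$. For a real root $\beta$ put
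\[ r_\beta=(\beta|\beta)/2,\qquad \xi_\beta=(\xi|\beta)/r_\beta, \]
and abbreviate these to $r_i,\xi_i$ when $\beta=\alpha_i$. The real roots are the $\alpha+jr_\alpha\delta$, where $\alpha$ is a coroot of $G$ and $j\in\Z$. The roots of $G$ are the functions $a\mapsto a_\alpha$ on $\mathfrak t$.

Throughout, $\lambda$ is a real dominant integral weight of level $k\geq1$ and $\mu\in\lambda+Q$. The weight $\xi\in\h^*$ is a variable, and $\kappa=(\xi|\delta)$ is its level. ``Generic'' means outside a countable union of hypersurfaces.

\subsection{}
Let $\mathfrak s^+$ be the centralizer of $\sum e_i$ in $\n^+$. The Brylinski filtration has as its $p$th step the vectors of $L(\lambda)$ killed by $x^{p+1}$ for all $x\in\mathfrak s^+$. We use the following result.

\begin{theorem}[Slofstra {\cite[Theorem 2.3]{Sl}}]\label{thm:sl}
Let $\mu$ be a dominant weight of $L(\lambda)$. Then $H^i(\n^+,\Sym(\g/\mathfrak b)\otimes L(\lambda))_\mu$ vanishes for $i>0$. For $i=0$ it is isomorphic, when graded by symmetric degree, to $\gr L(\lambda)_\mu$.
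\end{theorem}

\subsection{}
Let $M_\xi$ be the Verma module with highest weight $\xi-\rho$. Highest weight modules carry the contravariant forms $\langle\,,\rangle$ for which $e_i$ is adjoint to $f_i$ and the highest weight vector has norm $1$. For generic $\xi$ there is an orthogonal decomposition
\begin{equation}\label{eq:dec}
M_\xi\otimes L(\lambda)=\bigoplus_\mu M_{\xi+\mu}\otimes\M_\mu,
\end{equation}
where $\M_\mu$ is the space of singular vectors of weight $\xi-\rho+\mu$. Taking the coefficient of the highest weight vector of $M_\xi$ gives an isomorphism $\pi:\M_\mu\to L(\lambda)_\mu$; see \cite{EV}.

The product of the weight spaces of $M_\xi$ contains a unique vector $w_\xi$ that begins with the highest weight vector and satisfies $e_iw_\xi=w_\xi$ for all $i$. If $v_\lambda$ is the highest weight vector of $L(\lambda)$, then $w_\xi\otimes v_\lambda$ satisfies the same equations. Hence there are unique vectors $u_\mu\in\M_\mu$ with
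\begin{equation}\label{eq:u}
w_\xi\otimes v_\lambda=\sum_\mu w_{\xi+\mu}\otimes u_\mu .
\end{equation}

\subsection{}
The algebra $\g$ is the affinization of a simply-laced simple Lie algebra $\dg$, twisted by a diagram automorphism $\sigma$. (If $G$ is simply-laced, then $\dg=\Lie G$ and $\sigma=1$.) Let $V$ be the universal affine vertex algebra of $\dg$ at level $\kappa-(\rho|\delta)$, and $L_k$ the simple one at level $k$. The \emph{diagonal coset} is
\[ \cs=(V\otimes L_k)^{\dg[t]}. \]
The space \eqref{eq:dec} is a $\sigma$-twisted $V\otimes L_k$-module \cite{Li}, so $\cs$ acts on
\[ \M_{[\mu]}=\bigoplus_{j\in\Z}\M_{\mu+j\delta}. \]
For $A\in\cs$, let $A_n$ be the component of $Y(A,1)$ that raises weights by $n\delta$. Let $F^p\cs$ consist of the elements of PBW degree at most $p$ in the factor $V$. It contains all elements of conformal weight at most $p$.

\subsection{}
Let $\ell=\PP^2\setminus\C^2$. Let $\Bun^d$ be the moduli space of $G$-bundles on $\PP^2$ with instanton number $d$, framed along $\ell$, and let $\U^d$ be its Uhlenbeck space \cite{BFG}. A point of $\U^d$ is a framed bundle together with an effective $0$-cycle on $\C^2$. The torus $\TT=T\times(\C^*)^2$ acts by changing the framing and scaling $\C^2$. It has a unique fixed point $0\in\U^d$, which is attractive. We write elements of $\Lie\TT$ as $(a,\ep_1,\ep_2)$.

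Put $\zeta=e^{2\pi i/k}$ and
\[ g_\mu=(e^{2\pi i\bar\mu/k},\zeta^{-1},\zeta)\in\TT,\qquad
d(\mu)=\tfrac12(|\lambda|^2-|\mu|^2)\in\Z . \]
If $g_\mu$ fixes a framed bundle, it acts on the fibre at the origin through a conjugacy class of $G$, the \emph{holonomy}. Following \cite{BF}, let $\Bun^\lambda_\mu\subset\Bun^{d(\mu)}$ consist of the $g_\mu$-fixed bundles with holonomy $e^{2\pi i\bar\lambda/k}$, and let $\U^\lambda_\mu$ be its closure in $\U^{d(\mu)}$. It is empty if $d(\mu)<0$. It has pure dimension, by the Lefschetz formula applied to the tangent spaces.

The \emph{equivariant volume} of a closed $\TT$-stable subvariety $Y$ is the rational function on $\Lie\TT$ defined by $[Y]=\vol(Y)[0]$ in the localized equivariant Chow group. It is often written $\int_Y1$. It is homogeneous, so we may normalize $\ep_1+\ep_2=1$. Let $Z^\lambda_\mu(\xi)$ be the value of $\vol(\U^\lambda_\mu)$ at
\begin{equation}\label{eq:dict}
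\ep_1=1+\kappa/k,\qquad \ep_2=-\kappa/k,\qquad a=\bar\xi+\ep_2\bar\mu .
\end{equation}
The instanton partition function of pure gauge theory on $\C^2/\Z_k$, with the given holonomies, is $\sum_jZ^\lambda_{\mu-j\delta}\,q^j$.

\subsection{}
Put
\begin{equation}\label{eq:E}
E_\mu(\xi)=\prod_{\beta>0,\ \mu_\beta<0}\ \prod_{j=0}^{-\mu_\beta-1}(\xi_\beta-j)(j+1-\xi_\beta).
\end{equation}
This is a finite product over real roots, equal to $1$ when $\mu$ is dominant. We can now state the main result.

\begin{theorem}\label{thm:main}
For every $G$, every $\lambda$ of level $k\geq 1$ and every $\mu\in\lambda+Q$,
\[ Z^\lambda_\mu(\xi)=(-1)^{\hgt(\lambda-\mu)}\,E_\mu(\xi)\,\langle u_\mu,u_\mu\rangle . \]
In particular, for dominant $\mu$ the volume of $\U^\lambda_\mu$ is $(-1)^{\hgt(\lambda-\mu)}\langle u_\mu,u_\mu\rangle$.
\end{theorem}

\subsection{}
The next theorem interprets the right-hand side. Let $\mathbf M=U(\g)/U(\g)\n^+$ be the universal Verma module, with its PBW filtration. It is a right module over $R=U(\h)$ and specializes to each $M_\xi$. Let $\M^R_\mu$ be the $R$-module of $\n^+$-invariants of adjoint weight $\mu$ in $\mathbf M\otimes L(\lambda)$.

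\begin{theorem}\label{thm:coset}
Let $\xi$ be generic and let $\mu$ be a weight of $L(\lambda)$.
\begin{enumerate}
\item[(a)] The $\cs$-module $\M_{[\mu]}$ is irreducible.
\item[(b)] The sum $\sum_j u_{\mu+j\delta}$ is a Whittaker vector. Namely, let $A\in F^p\cs$ and $n\geq1$. Then $A_nu_\mu=0$ if $nh>p$. If $nh=p$, then $A_nu_\mu=\psi\, u_{\mu+n\delta}$ for a scalar $\psi$ independent of $\mu$ and $\bar\xi$.
\item[(c)] Let $\mu$ be dominant. Then $\M_\mu^R$ has an $R$-basis $s_1,\dots,s_l$ whose PBW degrees are the degrees of a homogeneous basis of $\gr L(\lambda)_\mu$. Exactly one of them, say $s_l$, has the top degree $\hgt(\lambda-\mu)$. After scaling $s_l$ by a constant, $\langle u_\mu,s_j\rangle=\delta_{jl}$.
\end{enumerate}
\end{theorem}

Thus, up to sign, $Z^\lambda_\mu$ is the diagonal entry of the inverse Gram matrix at the top step of the Brylinski filtration. For general $k$ we do not claim that the equations in (b) alone determine the vector; \eqref{eq:u} and (c) do.

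\subsection{}
For $\gamma\in Q_+$ put
\begin{equation}\label{eq:J}
J_\gamma(\xi)=\sum_{(i_1,\dots,i_p)}\ \prod_{j=1}^p\frac{2r_{i_j}}{2(\xi|\gamma_j)-|\gamma_j|^2},
\qquad \gamma_j=\alpha_{i_1}+\dots+\alpha_{i_j},
\end{equation}
where the sum is over all words with $\gamma_p=\gamma$.

\begin{cor}\label{cor:closed}
For dominant $\mu$,
\[ Z^\lambda_\mu(\xi)=(-1)^{\hgt(\lambda-\mu)}\sum_{\gamma+\gamma'=\lambda-\mu}J_\gamma(\xi)\,J_{\gamma'}(-\xi-\mu). \]
Suppose that $\ep_1,\ep_2\notin\mathbb R_{\leq0}$. Then for $a$ outside a locally finite union of hyperplanes, $\sum_{j\geq0}Z^\lambda_{\mu-j\delta}\,q^j$ is an entire function of $q$.
\end{cor}

For convergence results with unitary gauge groups on $\C^2$, see \cite{LF}.

\begin{cor}\label{cor:res}
Let $\lambda=\lambda^1+\dots+\lambda^s$, with each $\lambda^j$ dominant integral of positive level, and let $\mu$ be dominant. Then
\[ Z^\lambda_\mu(\xi)=\sum_{\mu^1+\dots+\mu^s=\mu}\ \prod_{j=1}^s\frac{Z^{\lambda^j}_{\mu^j}(\xi^j)}{E_{\mu^j}(\xi^j)},
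\qquad \xi^j=\xi+\mu^1+\dots+\mu^{j-1}, \]
where $\mu^j$ runs over the weights of $L(\lambda^j)$.
\end{cor}

If all $\lambda^j$ have level one, the $j$th volume is taken on $\C^2$ with weights $j\ep_1-(k-j)\ep_2$ and $(k-j+1)\ep_2-(j-1)\ep_1$. These are the tangent weights at the $j$th fixed point of the minimal resolution of $\C^2/\Z_k$. For unitary groups, relations of this form were proposed in \cite{BMTY,IMO,ABT} and proved for $k=2$ in \cite{Oh}.

\section{Structure of $\U^\lambda_\mu$}\label{sec:geom}
We fix $\lambda$, write $Z_\mu=Z^\lambda_\mu$, and regard it as a rational function of $\bar\xi$ over $\C(\kappa)$. Given a real root $\beta$ with classical part $\alpha$ and an integer $m$, put
\begin{equation}\label{eq:prime}
n=m+\mu_\beta,\qquad \mu'=\mu+m\beta,\qquad \xi'=\xi-m\beta .
\end{equation}
Direct calculation from \eqref{eq:dict} gives
\begin{equation}\label{eq:chi}
m-\xi_\beta=m\ep_1+n\ep_2-a_\alpha,\qquad d(\mu')=d(\mu)-r_\alpha mn,
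\end{equation}
and shows that $(\xi',\mu')$ corresponds to $(a-m\ep_1\alpha,\ep_1,\ep_2)$. We call the hyperplane $\xi_\beta=m$ \emph{resonant} for $\mu$ if $m,n\geq1$.

We shall use formal sums of symbols $[\varphi]$, where $\varphi$ is an affine function on this hyperplane. Put
\[ \Theta_\mu(\xi)=\sum_{\eta\text{ real root}}\ \ \sum_{p\geq\max(0,-\mu_\eta)}[\xi_\eta-p]. \]
Each symbol occurs finitely many times. The goal of this section is the following recursion.

\begin{theorem}\label{thm:geom}
\begin{enumerate}
\item[(a)] If $d(\mu)>0$, then $Z_\mu\to0$ as $\bar\xi\to\infty$ along a generic line.
\item[(b)] The poles of $Z_\mu$ are simple and lie on resonant hyperplanes.
\item[(c)] On a resonant hyperplane, $\Theta_\mu(\xi)-\Theta_{\mu'}(\xi')$ is a finite sum $[0]+\sum_j[\varphi_j]$ with all $\varphi_j\neq0$, and
\[ (m-\xi_\beta)Z_\mu(\xi)\big|_{\xi_\beta=m}=\frac{Z_{\mu'}(\xi')}{\prod_j\varphi_j}. \]
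\end{enumerate}
\end{theorem}

\subsection{Equivariant volumes}
The volume is the equivariant multiplicity at $0$ in the sense of \cite[\S4]{Bri}. At a fixed point whose Zariski tangent space has no zero weight, this multiplicity depends only on the tangent cone, and hence only on the formal neighbourhood.

\begin{lemma}\label{lem:vol}
Let $Y\subset\U^d$ be closed, $\TT$-stable and of pure dimension. Let $\chi\neq 0$ be a character of $\TT$ and $\bS=\ker\chi$.
\begin{enumerate}
\item[(a)] If $T$ acts nontrivially on each component of $Y$, then $\vol(Y)\to0$ as $a\to\infty$ along a generic line.
\item[(b)] If $Y^{\bS^\circ}\subset\{0\}$, then $\vol(Y)$ is regular along $\chi=0$.
\item[(c)] Suppose that $C=Y^{\bS^\circ}$ is an orbit closure $\overline{\TT p}$ whose normalization is the line of weight $\chi$. Let $f$ be an $\bS^\circ$-invariant function restricting to a local parameter of $C$ at $p$. Then $\chi\vol(Y)$ is regular along $\chi=0$. Its restriction is the $\bS^\circ$-equivariant multiplicity of $\{f=0\}$ at $p$.
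\end{enumerate}
\end{lemma}
\begin{proof}
Let $Y'$ be an irreducible $\TT$-stable subvariety on which a subtorus acts nontrivially. There is then a nonzero function $f'$ on $Y'$ with $f'(ty)=\chi'(t)f'(y)$, where $\chi'$ is nontrivial on that subtorus. We have $[Y']=[\operatorname{div}f']/\chi'$.

Apply this repeatedly with the subtorus $T$. Since the volume of a subvariety fixed by $T$ does not depend on $a$, we get (a). With the subtorus $\bS^\circ$, we express $[Y]$ through cycles in $Y^{\bS^\circ}$, with coefficients regular along $\chi=0$. This gives (b). In (c) we have $[0]=\chi[C]$, so $[Y]=\theta[C]$ with $\theta=\chi\vol(Y)$ regular along $\chi=0$. Restrict this identity to $\bS^\circ$ and intersect it with $f=0$ near $p$.
\end{proof}

\subsection{One-dimensional orbits}
Let $x,y$ be the coordinates on $\C^2$. The surface $X=\PP^2\setminus\{0\}$ is covered by $U_1=\Spec\C[1/x,y/x]$ and $U_2=\Spec\C[1/y,x/y]$. Every $G$-bundle on $X$ extends uniquely to $\PP^2$.

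Let $\alpha$ be a coroot of $G$, let $m,n\geq1$ and let $s\in\C^*$. Let $\F_s$ be the framed bundle whose transition function on $U_1\cap U_2$, written in the subgroup $SL_2\subset G$ attached to $\alpha$, is
\[ \begin{pmatrix}1&0\\ s\,x^{-m}y^{-n}&1\end{pmatrix}. \]
The torus $\TT$ scales $s$ by the character $\chi_{\alpha,m,n}=m\ep_1+n\ep_2-a_\alpha$.

\begin{lemma}\label{lem:orbits}
Let $\chi$ be a character of $\TT$ that is nontrivial on $T$, and let $\bS=\ker\chi$. If $\bS^\circ$ fixes a nontrivial framed bundle, then $\chi$ is proportional to a unique $\chi_{\alpha,m,n}$, and the bundle is $\F_s$ for a unique $s$.
\end{lemma}
\begin{proof}
Framed bundles have no automorphisms, so a fixed bundle is $\bS^\circ$-equivariant. It reduces to the centralizer of the codimension one subtorus $(\bS\cap T)^\circ$ of $T$. Framed torus bundles are trivial, so it reduces further to a root subgroup $SL_2$. We may therefore work with a vector bundle of rank two, after replacing $\bS^\circ$ by a finite cover.

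On each $U_i$, lift the two framing vectors to sections that are weight vectors. The locus where these sections are dependent is closed, invariant and disjoint from $\ell$. It is empty, because $\bS^\circ$ surjects onto $(\C^*)^2$. For the same reason the entries of the transition matrix are monomials. Since the matrix is the identity on $\ell$, its diagonal entries are $1$. The other two entries are multiples of mutually inverse monomials and vanish on $\ell$, so at most one is nonzero. Write it as $s\,x^{-m}y^{-n}$, with $m+n>0$.

If $m\leq0$ or $n\leq0$, this monomial is regular on one of the $U_i$ and the bundle is trivial. Otherwise neither it nor its inverse is regular on either chart. The weight bases are then unique, and so is $s$.
\end{proof}

From now on $\F=\F_1$ and $\bS=\ker\chi_{\alpha,m,n}$. The factorization
\[ \begin{pmatrix}1&0\\x^{-m}y^{-n}&1\end{pmatrix}
=\begin{pmatrix}x^m&y^n\\0&x^{-m}\end{pmatrix}
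\begin{pmatrix}x^m&y^n\\-y^{-n}&0\end{pmatrix}^{-1} \]
trivializes $\F$ on $\C^2$. It shows that the rank two bundle has a section with zero scheme $x^m=y^n=0$, so $\F$ has instanton number $r_\alpha mn$. It also gives an $\bS$-equivariant isomorphism
\begin{equation}\label{eq:triv}
\F|_{\C^2}\cong\F'|_{\C^2},
\end{equation}
where $\F'$ is the trivial framed bundle, on which $\bS$ acts through
\begin{equation}\label{eq:twist}
\bS\to\TT,\qquad (t,t_1,t_2)\mapsto(t\,\alpha(t_1)^{-m},t_1,t_2).
\end{equation}

The tangent space at $\F$ is $H=H^1(\PP^2,\ad\F(-\ell))$, and the other cohomology groups of this sheaf vanish. Compare the Lefschetz formulas for $\F$ and for the trivial bundle with the untwisted action. The contributions from $\ell$ agree. With $a'=a-m\ep_1\alpha$, we obtain the identity of characters of $\bS$
\begin{equation}\label{eq:H}
\operatorname{ch}H=\sum_{\alpha'}\frac{e^{a_{\alpha'}}-e^{a'_{\alpha'}}}{(1-e^{-\ep_1})(1-e^{-\ep_2})},
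\end{equation}
where $\alpha'$ runs over the coroots of $G$.

Finally, $g_\mu\in\bS$ if and only if $n-m\equiv\bar\mu_\alpha\pmod k$. This means that $n=m+\mu_\beta$ for a real root $\beta$ with classical part $\alpha$, necessarily unique. In that case \eqref{eq:twist} sends $g_\mu$ to $g_{\mu'}$.

\subsection{A local product theorem}
Assume that $g_\mu\in\bS$ and $d(\mu')\geq0$. Let $p\in\U^{d(\mu)}$ consist of $\F$ and the cycle $d(\mu')\cdot 0$.

We use the following model of the Uhlenbeck space. It agrees with that of \cite{BFG} up to finite birational maps, which do not change volumes. Choose a faithful representation $\mathsf V$ of $G$ whose character separates the finitely many conjugacy classes with central $k$th power. A sum of the fundamental representations with suitable multiplicities will do. Let $c$ and $c'$ be $d(\mu)$ and $d(\mu')$ times the Dynkin index of $\mathsf V$.

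Let $\mathsf A_c$ be the scheme of ADHM data $[B_1,B_2]+ij=0$ on $\C^c$ with framing space $\mathsf V$. The monad construction identifies the stack $[\mathsf A_c/GL_c]$ with the stack of framed perverse coherent sheaves on $\PP^2$ \cite[\S5]{BFG}. These are the complexes with torsion-free $\mathcal H^0$, finite length $\mathcal H^1$ and no other cohomology. The closed orbits are the sums of a vector bundle and shifted skyscraper sheaves $\mathcal O_z[-1]$. The closed orbits with trivial stabilizer are the vector bundles.

Embed $GL(\mathsf V)/G$ as a closed orbit in a representation, so that a reduction to $G$ is a section of an associated vector bundle. The framing gives a reduction on $\ell$. Its extension to each infinitesimal neighbourhood of $\ell$ is unique if it exists, because $H^0(\ell,\mathcal O(-j))=0$ for $j>0$. Existence is a closed condition. Let $\mathsf A_c^G$ be the closed subscheme on which all these extensions exist.

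For a vector bundle on the complement of a finite subset of $\C^2$ in $\PP^2$, restriction to the formal neighbourhood of $\ell$ is bijective on $H^0$ and injective on $H^1$. Hence a formal reduction extends uniquely to that complement, and the same holds for nilpotent deformations. Thus $\Bun^{d(\mu)}$ is the locus of vector bundles in $\mathsf A^G_c\git GL_c$, and we take closures there.

\begin{prop}\label{prop:local}
The formal neighbourhood of $p$ in $\U^\lambda_\mu$ is $\bS$-equivariantly isomorphic to that of $(0,0)$ in $H^{g_\mu}\times\U^\lambda_{\mu'}$, where $\bS$ acts on the second factor through \eqref{eq:twist}. In particular, $p\in\U^\lambda_\mu$ if and only if $\U^\lambda_{\mu'}$ is nonempty.
\end{prop}
\begin{proof}
\emph{Step 1: bundles on $X$.} Let $A$ be a finitely generated $\C$-algebra with nilradical $\m$. Let $\mathfrak B(A)$ be the set of framed $G$-bundles on $X_A$ that reduce to $\F$ modulo $\m$. Define $\mathfrak B'(A)$ in the same way using $\F'$.

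Let $\mathfrak p_1,\mathfrak p_2,\mathfrak p$ be the sections of $\ad\F(-\ell)$ on $U_1$, $U_2$, $U_1\cap U_2$. We have $\mathfrak p_1\cap\mathfrak p_2=0$. Choose an $\bS$-stable splitting $\mathfrak p=\mathfrak p_1\oplus\mathfrak d\oplus\mathfrak p_2$. Deformations are trivial on the affine charts, so they are given by transition functions in $\exp(\mathfrak p\otimes\m)$. By induction on powers of $\m$, each of these factors uniquely as a product of exponentials from $\mathfrak p_1\otimes\m$, $\mathfrak d\otimes\m$ and $\mathfrak p_2\otimes\m$. Therefore $\mathfrak B(A)=\mathfrak d\otimes\m$. Likewise $\mathfrak B'(A)=\mathfrak d'\otimes\m$, where
\[ \mathfrak d'=\Lie G\otimes x^{-1}y^{-1}\C[x^{-1},y^{-1}]. \]

By \eqref{eq:triv}, $\mathfrak d'$ represents $H^1(\C^2\setminus0,\ad\F)$. The Mayer--Vietoris sequence of $\PP^2=X\cup\C^2$ gives an exact sequence
\[ 0\to H\to\mathfrak d\to\mathfrak d'\to H^2(\PP^2,\ad\F(-\ell))=0 . \]
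Choose an equivariant projection $\pr_H:\mathfrak d\to H$. For $z\in\mathfrak d\otimes\m$, restrict $\exp z$ to $xy\neq0$ and use \eqref{eq:triv}. There is a unique factorization
\[ \exp z=\exp z_1\,\exp z'\,\exp z_2 \]
in which $z'\in\mathfrak d'\otimes\m$, the coefficients of $z_1$ lie in $\m[x^{\pm1},y]$, and those of $z_2$ lie in $y^{-1}\m[x,y^{-1}]$. The map $z\mapsto(\pr_Hz,z')$ has invertible linear term, so it is bijective. We get a natural $\bS$-equivariant bijection
\begin{equation}\label{eq:B}
\mathfrak B(A)\cong(H\otimes\m)\times\mathfrak B'(A).
\end{equation}
Moreover, $\exp z_1$ and $\exp z_2$ give a natural isomorphism between corresponding bundles on $\C^2\setminus0$.

\emph{Step 2: complexes on $\PP^2$.} The point $p$ is represented by $\mathcal E=\F_{\mathsf V}\oplus\mathcal O_0^{c'}[-1]$. Define $\mathcal E'$ in the same way using $\F'$. Let $\mathfrak X$ and $\mathfrak X'$ be the formal completions of $[\mathsf A_c^G/GL_c]$ and $[\mathsf A_{c'}^G/GL_{c'}]$ at these points.

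Perverse coherent sheaves have no negative local Ext groups, so they glue in the Zariski topology. An $A$-point of $\mathfrak X$ is therefore a triple: a bundle $\mathcal P\in\mathfrak B(A)$, a perfect complex on $\C^2_A$, and an identification of this complex with $\mathcal P_{\mathsf V}$ away from the origin. Modulo $\m$, the last two data must be isomorphic to those of $\mathcal E$, locally on $\Spec A$. By \eqref{eq:triv}, this condition is the same for $\mathcal E$ and $\mathcal E'$. Keeping the complex on $\C^2_A$ and changing $\mathcal P$ by \eqref{eq:B} thus gives an $\bS$-equivariant isomorphism $\mathfrak X\cong\widehat H\times\mathfrak X'$. It is the identity on the stabilizer $GL_{c'}$.

\emph{Step 3: quotients.} Put $K=\bS\times GL_{c'}$. Let $\Sigma\subset\mathsf A^G_c$ be a $K$-stable \'etale slice at $\mathcal E$ \cite{Lu}, and put $\Sigma'=H\times\mathsf A_{c'}^G$. Step 2 gives $[\widehat\Sigma/K]\cong[\widehat\Sigma'/K]$. Since $K$ is reductive, a $K$-torsor on an infinitesimal thickening of $BK$ is determined by its restriction to $BK$. Hence $\widehat\Sigma\cong\widehat\Sigma'$, equivariantly for $K$.

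Taking $GL_{c'}$-invariant functions identifies the completion of $\mathsf A^G_c\git GL_c$ at $p$ with that of $H\times\mathsf A^G_{c'}\git GL_{c'}$ at the origin. Taking $GL_{c'}$-finite functions identifies the base changes of $\Sigma$ and $\Sigma'$ to these completions.

The loci of vector bundles correspond, since they are the loci of closed orbits with trivial stabilizer. So do their $g_\mu$-fixed parts. A point of the slice above such a fixed bundle is fixed by $(g_\mu,b)$ for a unique $b\in GL_{c'}$. The trace of its holonomy on $\mathsf V$ is the alternating trace of $(g_\mu,b)$ on the terms of the monad at the origin. This is the trace on the derived fibre of $\mathcal E$ at the origin, which by \eqref{eq:triv} is the same as for $\mathcal E'$. By the choice of $\mathsf V$, the holonomies agree.

Thus $\Bun^\lambda_\mu$ corresponds to $H^{g_\mu}\times\Bun^\lambda_{\mu'}$. Completion is flat, so it commutes with taking closures.
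\end{proof}

\subsection{Proof of Theorem~\ref{thm:geom}}
A framed bundle fixed by $T$ is trivial, so (a) follows from Lemma~\ref{lem:vol}(a).

A pole in $a$ lies on a hyperplane $\chi=0$, where $\chi$ is a character nontrivial on $T$. A point fixed by $(\ker\chi)^\circ$ consists of a fixed bundle and a cycle supported at the origin. By Lemmas~\ref{lem:vol}(b) and~\ref{lem:orbits}, a pole can occur only for $\chi=\chi_{\alpha,m,n}$ with $g_\mu\in\bS$. By \eqref{eq:chi}, the hyperplane is then resonant. The pole is simple by Lemma~\ref{lem:vol}(c). This proves (b).

The $\bS^\circ$-fixed part of $H$ is the tangent line to the curve $\{\F_s\}$. So $H^{g_\mu}=\C\oplus\mathcal N$, where $\mathcal N$ has nonzero weights $\varphi_j$. Expand \eqref{eq:H} in powers of $e^{-\ep_1}$ and $e^{-\ep_2}$. The character $a_{\alpha'}-i\ep_1-j\ep_2$ is trivial on $g_\mu$ exactly when $j=i+\mu_\eta$ for a real root $\eta$ with classical part $\alpha'$. Its value is then $\xi_\eta-i$. The same applies to the primed terms. Hence
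\[ [0]+\sum_j[\varphi_j]=\Theta_\mu(\xi)-\Theta_{\mu'}(\xi'). \]

If $\U^\lambda_{\mu'}$ is empty, then $\U^\lambda_\mu$ does not contain the fixed curve, and both sides of the residue formula vanish. Otherwise, by Proposition~\ref{prop:local}, the divisor in Lemma~\ref{lem:vol}(c) is formally isomorphic to $\mathcal N\times\U^\lambda_{\mu'}$. The image of \eqref{eq:twist} contains the cocharacter $(0,n,m)$, which contracts $\U^\lambda_{\mu'}$. So the tangent space has no zero weight, and the multiplicity is $Z_{\mu'}(\xi')/\prod_j\varphi_j$. \qed

\section{Representations of $\cs$}\label{sec:coset}
This section proves Theorem~\ref{thm:coset}. Let $\dot G$ be the adjoint group of $\dg$, and $T_0\subset\dot G$ the torus whose Lie algebra is the $\sigma$-fixed part of the Cartan subalgebra.

\subsection{The limit $\kappa\to\infty$}
As in \cite{CL}, the coset degenerates to $L_k^{\dot G}$. For $k=1$ this is the $\walg$-algebra of \cite{GSV2}. We need to follow the modules in this limit.

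Define $V$ over the local ring of the point $\kappa=\infty$, using the currents divided by $\kappa$ as generators. At $\kappa=\infty$ it becomes the ring of functions on connections $\partial+\mathcal A$, with $\mathcal A\in\dg[[t]]$. The group $\exp(t\dg[[t]])$ acts simply transitively on these. So the natural map from $V$ to the graded dual of $U(t\dg[t])$ is an isomorphism at $\kappa=\infty$, and hence over the local ring.

Consequently each $B\in L_k^{\dot G}$ is the vacuum component of a unique $B^\kappa\in\cs$ with coefficients regular at $\kappa=\infty$. Its limit is an $L_k$-valued function $B(\mathcal A)$. For Cartan-valued $\mathcal A=\sum_{j\geq 0}\mathcal A_jt^j$, invariance gives
\begin{equation}\label{eq:BA}
B(\mathcal A)=\exp\Big(-\sum_{j\geq0}\frac{\mathcal A_j\otimes t^{j+1}}{j+1}\Big)B .
\end{equation}

Transport the modes of $B^\kappa$ to $L(\lambda)$ by $\pi$. Consider a product of $p$ current modes acting on $M_\xi$, and reorder it according to $\n^-,\h,\n^+$. Factors in $\n^-$ are killed by $\pi$. Factors in $\n^+$ can be moved to $L(\lambda)$, since they act on a singular vector. The result is a polynomial in $\xi$ of degree at most $p$, and of smaller degree unless all the original factors lie in $\h$.

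Now put $\bar\xi=\kappa x$ with $x\in\Lie T_0$, and let $\kappa\to\infty$. By the last paragraph, the rescaled currents are replaced by $x/z$. By \eqref{eq:BA}, the field of $B^\kappa$ tends to $Y(\Delta(-x,z)B,z)$, where $\Delta$ is Li's operator \cite{Li}. The limit is therefore the restriction to $L_k^{\dot G}$ of a $\tau$-twisted $L_k$-module structure on $L(\lambda)$. Here $\tau\in\sigma T_0$ is the product of $\sigma$ and the inner automorphism determined by $x$. Choose $x$ rational and such that the centralizer of $\tau$ in $\dot G$ is $T_0$.

\subsection{Irreducibility}
In this subsection $Y$ denotes the $\tau$-twisted vertex operators. Let $D$ be a finite sum of $L_0$-eigenspaces of $L(\lambda)$. For $v\in L_k$ put $\varrho(v)=\pr_DY(v,1)|_D$. We claim that
\begin{equation}\label{eq:dense}
\varrho(L_k^{\dot G})=(\End D)^{T_0}.
\end{equation}
Surjectivity is an open condition. So \eqref{eq:dense} implies that, for generic $\xi$, the modes of $\cs$ induce all endomorphisms of every finite truncation of $\M_{[\mu]}$. Submodules are graded by $L_0$, so this gives part (a).

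To prove \eqref{eq:dense} we treat all conjugates of $\tau$ at once, as is done for finite groups in \cite{MT}. Let $\mathcal B$ be the space of functions $b\mapsto\varrho(bv)$ on $\dot G$, for $v\in L_k$. These are sections of the vector bundle with fibre $\End D$ on the affine variety $T_0\backslash\dot G$. Let $\mathcal B'$ be the span of the sections
\[ b\mapsto\pr_D(by^1)_{m_1}\cdots(by^s)_{m_s}|_D\qquad(y^j\in\dg,\ m_j\in\mathbb Q), \]
where the subscripts denote modes of twisted currents.

We first show that $\mathcal B'\subset\mathcal B$. Let $y\in\dg$, $v\in L_k$ and $P\gg0$. By locality,
\[ (z-1)^P\pr_DY(by,z)Y(bv,1)|_D \]
involves only a finite set of rational powers of $z$, independent of $b$. By the product formula of \cite[Proposition 3.2]{BM}, its $j$th derivative at $z=1$ is $j!\,\varrho(b(y_{(P-1-j)}v))$. By Vandermonde's determinant, the coefficient of each power of $z$ lies in $\mathcal B$. Dividing by $(z-1)^P$ shows that $b\mapsto\pr_D(by)_mY(bv,1)|_D$ lies in $\mathcal B$. Induction on $s$, enlarging $D$ at each step, gives the inclusion.

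Next, let $\pr_m$ be the projection to the eigenspace of $\tau$ in $\dg$ whose modes lie in $m+\Z$. Then
\[ [(by)_m,(by')_{-m}]-[(by)_{m-1},(by')_{1-m}]=k\,(\pr_m by\,|\,by'). \]
So $\mathcal B'$ is stable under multiplication by the matrix entries of $b^{-1}\tau b$. These generate $\C[T_0\backslash\dot G]$, because the conjugacy class of $\tau$ is closed. Moreover $\mathcal B'$ spans every fibre, by the density theorem applied to the irreducible $[\g,\g]$-module $L(\lambda)$. By Nakayama's lemma, $\mathcal B'$ contains all sections, and hence so does $\mathcal B$. Taking $\dot G$-invariants gives \eqref{eq:dense}.

\subsection{The Whittaker equations}
Use the principal grading, in which $\deg e_i=1$. For $A\in F^p\cs$, the mode $A_n$ is a sum of homogeneous terms $y\otimes x$. Here $y$ is a product of at most $p$ elements of $\g$, the operator $x$ acts on $L(\lambda)$, and $\deg y+\deg x=nh$.

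Suppose that $nh\geq p$, and apply such a term to $w_\xi\otimes v_\lambda$. If $\deg x>0$, then $xv_\lambda=0$. Otherwise $\deg y\geq p$. Reorder $y$ by increasing degree, noting that commutators shorten the product. Elements of degree at least $2$ kill $w_\xi$. Hence $yw_\xi=0$ unless $y$ is a product of exactly $p$ elements of degree $1$. In that case $nh=p$ and $\deg x=0$, so the term acts by a scalar independent of $\bar\xi$. There are finitely many such terms. Part (b) now follows from \eqref{eq:u}.

\begin{remark}
For $k=1$, $G$ simply-laced and $\kappa$ generic, $\cs$ is the principal $\walg$-algebra \cite{ACL}, and (b) gives the Whittaker conditions of \cite{BFN}. For $G=SL_2$ and $k=2$, the coset lies in the $N=1$ super-Virasoro algebra of \cite{GKO}, whose supercurrent has degree one in $V$. The argument above shows that its modes of index greater than $1/2$ kill $w_\xi\otimes v_\lambda$. So \eqref{eq:u} produces the Neveu--Schwarz and Ramond Whittaker vectors of \cite{BeFe,Ito}.
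\end{remark}

\subsection{The top step of the filtration}
Let $C^\bullet$ be the part of weight $\mu$ in the cochain complex of $\n^+$ with coefficients in $\mathbf M\otimes L(\lambda)$. It is a finite complex of filtered free $R$-modules of finite rank. Reducing $\gr C^\bullet$ modulo the augmentation ideal of $R$ gives the complex of Theorem~\ref{thm:sl}.

By the graded Nakayama lemma, $\gr C^\bullet$ is split exact in positive degrees. Its zeroth cohomology is free on lifts of a homogeneous basis of $\gr L(\lambda)_\mu$. The same then holds for $C^\bullet$. This gives the basis $s_j$, and shows that it specializes to a basis of $\M_\mu$.

Write $\lambda-\mu=\sum n_i\alpha_i$ and $N=\sum n_i$. The space $(\Sym(\g/\mathfrak b)\otimes L(\lambda))_\mu$ vanishes in degrees above $N$. In degree $N$ it is spanned by the invariant $\prod f_i^{n_i}\otimes v_\lambda$. Let $s_l$ be a lift of this element.

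For $s\in\M_\mu$ we have $\langle u_\mu,s\rangle=\langle w_\xi\otimes v_\lambda,s\rangle$. The vector $w_\xi$ is orthogonal to every PBW monomial containing a non-simple root vector, and pairs to $1$ with $\prod f_i^{n_i}$. So $\langle u_\mu,s\rangle$ is the coefficient of $\prod f_i^{n_i}\otimes v_\lambda$ in $s$. This is $1$ for $s_l$, and $0$ for vectors of degree less than $N$. Theorem~\ref{thm:coset} is proved. \qed

\section{Whittaker vectors and instantons}\label{sec:norms}
\subsection{The Toda recursion}
Let $w_{\xi,\gamma}$ be the component of $w_\xi$ of weight $\xi-\rho-\gamma$. Evaluating the Casimir operator on it gives, as in \cite{Br},
\begin{equation}\label{eq:toda}
(|\xi|^2-|\xi-\gamma|^2)\,\langle w_{\xi,\gamma},w_{\xi,\gamma}\rangle
=2\sum_ir_i\,\langle w_{\xi,\gamma-\alpha_i},w_{\xi,\gamma-\alpha_i}\rangle .
\end{equation}
Thus $\langle w_{\xi,\gamma},w_{\xi,\gamma}\rangle=J_\gamma(\xi)$. Put $\Psi_\xi=\sum_\gamma J_\gamma(\xi)e^{\xi-\gamma}$ and $c_\mu(\xi)=\langle u_\mu,u_\mu\rangle$. Note that $c_\mu=0$ unless $\mu$ is a weight of $L(\lambda)$. Taking norms of the weight components of \eqref{eq:u} gives
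\begin{equation}\label{eq:pieri}
e^\lambda\Psi_\xi=\sum_\mu c_\mu(\xi)\,\Psi_{\xi+\mu}.
\end{equation}

By \eqref{eq:toda}, $\Psi_\xi$ is an eigenfunction, with eigenvalue $|\xi|^2$, of the operator $e^\eta\mapsto|\eta|^2e^\eta+2\sum r_ie^{\eta-\alpha_i}$. This operator is symmetric for the pairing given by the constant term of a product. So the constant term of $\Psi_{\xi+\nu}\Psi_{-\xi-\mu}$ is $\delta_{\nu\mu}$, and
\begin{equation}\label{eq:closed}
c_\mu(\xi)=\sum_{\gamma+\gamma'=\lambda-\mu}J_\gamma(\xi)J_{\gamma'}(-\xi-\mu).
\end{equation}
Related identities for the difference Toda operator appear in \cite{FFJMM}.

By the Kac--Kazhdan determinant formula \cite{KK}, the poles of $J_\gamma$ in $\bar\xi$ lie on hyperplanes $\xi_\beta\in\Z$ with $\beta$ real. By \eqref{eq:J}, $J_\gamma\to0$ as $\bar\xi\to\infty$ along a generic line, provided $\gamma\neq0$. Both properties pass to $c_\mu$ for $\mu\neq\lambda$.

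\subsection{The hyperplanes of a simple root}
Put $b(m)=1/(m!\,(m-1)!)$ for $m\geq1$, and $b(m)=0$ for $m\leq0$.

\begin{lemma}\label{lem:rank1}
Use the notation \eqref{eq:prime} with $\beta=\alpha_i$.
\begin{enumerate}
\item[(a)] If $m\leq0\leq n$, then $c_\mu$ is regular along $\xi_i=m$.
\item[(b)] If $m,n\geq1$, then $(\xi_i-m)c_\mu(\xi)$ is regular along $\xi_i=m$, with restriction $b(m)c_{\mu'}(\xi')$.
\item[(c)] If $\mu_i\geq0$, then $c_\mu(\xi)=c_{s_i\mu}(s_i\xi)\prod_{j=0}^{\mu_i-1}(\xi_i+j)(\xi_i+j+1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In this proof, ``regular'' refers to the generic point of $\xi_i=m$. Let $\nu$ be an integral weight and put $l=m+\nu_i$. In the recursion \eqref{eq:toda} for $\Psi_{\xi+\nu}$, the factor on the left vanishes on the hyperplane only for $\gamma=0$ and $\gamma=l\alpha_i$. So $\Psi_{\xi+\nu}$ is regular if $l\leq 0$, and otherwise has a simple pole. In the latter case
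\[ J_{l\alpha_i}(\xi+\nu)=\frac1{l!\prod_{j=1}^l(\xi_i+\nu_i-j)} \]
has residue $b(l)$. The residues of the lower terms satisfy the recursion for $\Psi_{\xi+\nu-l\alpha_i}$. Therefore
\[ \widetilde\Psi_\nu=\Psi_{\xi+\nu}-\frac{b(l)}{\xi_i-m}\Psi_{\xi+\nu-l\alpha_i} \]
has regular coefficients in all cases. Its leading term is $e^{\xi+\nu}$. It follows that $e^\lambda\widetilde\Psi_0=\sum_\mu\tilde c_\mu\widetilde\Psi_\mu$ with all $\tilde c_\mu$ regular. Comparing with \eqref{eq:pieri} gives
\begin{equation}\label{eq:key}
c_\mu(\xi)-\frac{b(m)}{\xi_i-m}\,c_{\mu+m\alpha_i}(\xi-m\alpha_i)
=\tilde c_\mu-\frac{b(-n)}{\xi_i-m}\,\tilde c_{\mu-n\alpha_i}.
\end{equation}
Part (a) follows at once. For (b), note that $c_{\mu'}(\xi')$ is regular by (a), applied with $(-m,n)$ in place of $(m,n)$.

For (c), take $m\geq1$ so large that neither $\mu+m\alpha_i$ nor $\mu-n\alpha_i$ is a weight of $L(\lambda)$. Then \eqref{eq:key} gives $c_\mu=\tilde c_\mu$. Apply \eqref{eq:key} to $\mu-n\alpha_i$ and multiply by $\xi_i-m$. We find that $b(m)c_{s_i\mu}(s_i\xi)=b(n)c_\mu(\xi)$ on the hyperplane. So (c) holds on infinitely many parallel hyperplanes, and hence identically.
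\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Put $\widetilde Z_\mu=(-1)^{\hgt(\lambda-\mu)}E_\mu c_\mu$. If $\mu_i\geq0$, then \eqref{eq:E} gives
\[ E_{s_i\mu}(s_i\xi)=(-1)^{\mu_i}E_\mu(\xi)\prod_{j=0}^{\mu_i-1}(\xi_i+j)(\xi_i+j+1). \]
Together with Lemma~\ref{lem:rank1}(c), this shows that
\begin{equation}\label{eq:W}
\widetilde Z_{w\mu}(w\xi)=\widetilde Z_\mu(\xi)\qquad(w\in W).
\end{equation}
Clearly also $\Theta_{w\mu}(w\xi)=\Theta_\mu(\xi)$. We check that $\widetilde Z$ has the three properties in Theorem~\ref{thm:geom}.

For property (a), we may take $\mu$ dominant by \eqref{eq:W}. Then $\widetilde Z_\mu=\pm c_\mu$ and $\mu\neq\lambda$, so $\widetilde Z_\mu\to0$.

For property (b), consider a hyperplane $\xi_\beta=m$ with $m\in\Z$. Replacing $(\beta,m)$ by $(-\beta,-m)$ if necessary, we may assume that $m\leq0\leq n$ or that $m,n\geq1$. By \eqref{eq:W} we may also assume that $\beta=\alpha_i$. By Lemma~\ref{lem:rank1}, there is no pole in the first case, and at most a simple pole in the second.

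For property (c), let $\beta=\alpha_i$ and $m,n\geq1$. Lemma~\ref{lem:rank1}(b) gives
\begin{equation}\label{eq:algres}
(m-\xi_i)\widetilde Z_\mu(\xi)\big|_{\xi_i=m}
=(-1)^{m-1}b(m)\,\frac{E_\mu(\xi)}{E_{\mu'}(\xi')}\,\widetilde Z_{\mu'}(\xi').
\end{equation}
No factor of $E_\mu(\xi)$ or $E_{\mu'}(\xi')$ vanishes on the hyperplane. Indeed, only $\alpha_i$ can contribute constant factors. It does not occur in $E_{\mu'}$, since $\mu'_i=m+n>0$. In $E_\mu$ it contributes $(m-j)(j+1-m)$ for $0\leq j<m-n$, which is nonzero.

Let $X_\mu(\xi)$ be the sum of the symbols of the linear factors in \eqref{eq:E}. Let $\Theta^\pm(\xi)$ be the sum of the $[\xi_\eta-p]$ over all $p\geq0$ and all real roots with $\pm\eta>0$. Considering each pair of opposite roots separately, we find
\[ \Theta_\mu(\xi)=\Theta^+(\xi)+\Theta^-(\xi+\mu)-X_\mu(\xi). \]
Now $\xi'+\mu'=\xi+\mu$. On the hyperplane $\xi'=s_i\xi$, and $s_i$ permutes the positive roots other than $\alpha_i$. Hence
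\[ \Theta_\mu(\xi)-\Theta_{\mu'}(\xi')=\sum_{j=1-m}^m[j]-X_\mu(\xi)+X_{\mu'}(\xi'). \]
The product of the nonzero terms is
\[ \prod_j\varphi_j=(-1)^{m-1}m!\,(m-1)!\,\frac{E_{\mu'}(\xi')}{E_\mu(\xi)} . \]
So \eqref{eq:algres} is exactly the residue formula of Theorem~\ref{thm:geom}(c).

We conclude by induction on $d(\mu)$. Suppose that $d(\mu)\leq0$. By \cite[Proposition 11.4]{Kac}, $\mu$ is a weight of $L(\lambda)$ only if $\mu\in W\lambda$. By \eqref{eq:W}, $\widetilde Z_\mu$ is therefore $1$ for $\mu\in W\lambda$, and $0$ otherwise. On the other side, $\U^\lambda_\mu$ is empty unless $d(\mu)=0$ and $e^{2\pi i\bar\mu/k}$ is conjugate to $e^{2\pi i\bar\lambda/k}$, in which case it is a point. These two conditions say precisely that $\mu\in W\lambda$. Thus $Z_\mu=\widetilde Z_\mu$.

Suppose that $d(\mu)>0$. On every resonant hyperplane we have $d(\mu')<d(\mu)$, so $Z_\mu$ and $\widetilde Z_\mu$ have the same residues by induction. Their difference is a polynomial in $\bar\xi$ that tends to zero along generic lines. It therefore vanishes. \qed

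\begin{remark}
As an illustration, take $G=SL_2$, $\lambda=2\Lambda_0$ and $\mu=\lambda-\alpha_0$. Then $\U^\lambda_\mu=\C^2/\{\pm1\}$, which has volume $2/(1-a_\alpha^2)$. On the other side, $\xi_0=-a_\alpha$, and \eqref{eq:closed} gives $-c_\mu=2/(1-\xi_0^2)$.
\end{remark}

\subsection{Proofs of the corollaries}
The formula in Corollary~\ref{cor:closed} is Theorem~\ref{thm:main} combined with \eqref{eq:closed}. For the convergence, note that $\xi$ and $-\xi-\mu$ have levels $-k\ep_2$ and $-k\ep_1$, which lie outside $\mathbb R_{\geq0}$. For $\gamma=\bar\gamma+j\delta\in Q_+$ we have $j\geq0$ and
\[ 2(\xi|\gamma)-|\gamma|^2=2\kappa j-|\bar\gamma|^2+2(\bar\xi|\bar\gamma). \]
Since $\kappa\notin\mathbb R_{\geq0}$, the modulus of $2\kappa j-|\bar\gamma|^2$ is at least a positive constant times $j+|\bar\gamma|^2$. So, locally uniformly in $\bar\xi$, all but finitely many of these denominators have modulus at least a positive constant times $\hgt\gamma$.

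Away from the hyperplanes where one of them vanishes, \eqref{eq:J} gives
\[ \sum_{\hgt\gamma=p}|J_\gamma(\xi)|\leq C^p/p! \]
for some $C$. The same bound holds for $-\xi-\mu$, and it is unchanged when $\mu$ is shifted by multiples of $\delta$. Hence $|Z^\lambda_{\mu-j\delta}|\leq(2C)^N/N!$, where $N=\hgt(\lambda-\mu)+jh$. This proves Corollary~\ref{cor:closed}.

Finally, write $e^\lambda=e^{\lambda^s}\cdots e^{\lambda^1}$ and apply \eqref{eq:pieri} to each factor in turn. This expresses $c_\mu(\xi)$ as a sum of products of the corresponding coefficients for the $\lambda^j$, evaluated at the $\xi^j$. Theorem~\ref{thm:main} turns this identity into Corollary~\ref{cor:res}. \qed

\begin{thebibliography}{99}
\bibitem{AGT} L.~F. Alday, D. Gaiotto, Y. Tachikawa, \emph{Liouville correlation functions from four-dimensional gauge theories}, Lett. Math. Phys. 91 (2010).
\bibitem{ABT} M. Alfimov, A. Belavin, G. Tarnopolsky, \emph{Coset conformal field theory and instanton counting on $\C^2/\Z_p$}, arXiv:1306.3938.
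\bibitem{ACL} T. Arakawa, T. Creutzig, A. Linshaw, \emph{W-algebras as coset vertex algebras}, Invent. Math. 218 (2019).
\bibitem{BM} B. Bakalov, T. Milanov, \emph{W-constraints for the total descendant potential of a simple singularity}, Compos. Math. 149 (2013).
\bibitem{BeFe} V. Belavin, B. Feigin, \emph{Super Liouville conformal blocks from $N=2$ $SU(2)$ quiver gauge theories}, JHEP 07 (2011) 079.
\bibitem{BFT} M. Bershtein, B. Feigin, A. Trufanov, \emph{Highest-weight vectors and three-point functions in GKO coset decomposition}, arXiv:2404.14350.
\bibitem{BMTY} G. Bonelli, K. Maruyoshi, A. Tanzini, F. Yagi, \emph{$N=2$ gauge theories on toric singularities, blow-up formulae and W-algebrae}, JHEP 01 (2013) 014.
\bibitem{Br} A. Braverman, \emph{Instanton counting via affine Lie algebras I}, arXiv:math/0401409.
\bibitem{BF} A. Braverman, M. Finkelberg, \emph{Pursuing the double affine Grassmannian I}, Duke Math. J. 152 (2010).
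\bibitem{BFG} A. Braverman, M. Finkelberg, D. Gaitsgory, \emph{Uhlenbeck spaces via affine Lie algebras}, Progr. Math. 244, Birkh\"auser, 2006.
\bibitem{BFN} A. Braverman, M. Finkelberg, H. Nakajima, \emph{Instanton moduli spaces and $\walg$-algebras}, Ast\'erisque 385 (2016).
\bibitem{Bri} M. Brion, \emph{Equivariant Chow groups for torus actions}, Transform. Groups 2 (1997).
\bibitem{Bry} R.~K. Brylinski, \emph{Limits of weight spaces, Lusztig's $q$-analogs, and fiberings of adjoint orbits}, J. Amer. Math. Soc. 2 (1989).
\bibitem{CL} T. Creutzig, A. Linshaw, \emph{Cosets of affine vertex algebras inside larger structures}, J. Algebra 517 (2019).
\bibitem{EV} P. Etingof, A. Varchenko, \emph{Dynamical Weyl groups and applications}, Adv. Math. 167 (2002).
\bibitem{FL} V. Fateev, A. Litvinov, \emph{On AGT conjecture}, JHEP 02 (2010) 014.
\bibitem{FFJMM} B. Feigin, E. Feigin, M. Jimbo, T. Miwa, E. Mukhin, \emph{Fermionic formulas for eigenfunctions of the difference Toda Hamiltonian}, Lett. Math. Phys. 88 (2009).
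\bibitem{GR} V. Ginzburg, S. Riche, \emph{Differential operators on $G/U$ and the affine Grassmannian}, J. Inst. Math. Jussieu 14 (2015).
\bibitem{GKO} P. Goddard, A. Kent, D. Olive, \emph{Unitary representations of the Virasoro and super-Virasoro algebras}, Comm. Math. Phys. 103 (1986).
\bibitem{GSV1} S. Govindarajan, S.~S. Sharma, S. Viswanath, \emph{The Brylinski filtration for affine Kac-Moody algebras and representations of $\walg$-algebras}, arXiv:1912.13353.
\bibitem{GSV2} S. Govindarajan, S.~S. Sharma, S. Viswanath, \emph{The affine Brylinski filtration and $\walg$-algebras}, arXiv:2508.10365.
\bibitem{HJ} L. Hadasz, Z. Jask\'olski, \emph{Super-Liouville -- double Liouville correspondence}, JHEP 05 (2014) 124.
\bibitem{HJS} L. Hadasz, Z. Jask\'olski, P. Suchanek, \emph{Proving the AGT relation for $N_f=0,1,2$ antifundamentals}, arXiv:1004.1841.
\bibitem{Ito} Y. Ito, \emph{Ramond sector of super Liouville theory from instantons on an ALE space}, arXiv:1110.2176.
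\bibitem{IMO} Y. Ito, K. Maruyoshi, T. Okuda, \emph{Scheme dependence of instanton counting in ALE spaces}, JHEP 05 (2013) 045.
\bibitem{Kac} V. Kac, \emph{Infinite dimensional Lie algebras}, 3rd ed., Cambridge University Press, 1990.
\bibitem{KK} V. Kac, D. Kazhdan, \emph{Structure of representations with highest weight of infinite-dimensional Lie algebras}, Adv. Math. 34 (1979).
\bibitem{LF} B. Le Floch, \emph{Convergence of Nekrasov instanton sum for unitary quivers}, arXiv:2606.31953.
\bibitem{Li} H. Li, \emph{Local systems of twisted vertex operators, vertex operator superalgebras and twisted modules}, Contemp. Math. 193 (1996).
\bibitem{Lu} D. Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France 33 (1973).
\bibitem{MO} D. Maulik, A. Okounkov, \emph{Quantum groups and quantum cohomology}, Ast\'erisque 408 (2019).
\bibitem{MT} M. Miyamoto, K. Tanabe, \emph{Uniform product of $A_{g,n}(V)$ for an orbifold model $V$ and $G$-twisted Zhu algebra}, J. Algebra 274 (2004).
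\bibitem{NT} T. Nishioka, Y. Tachikawa, \emph{Central charges of para-Liouville and Toda theories from M5-branes}, Phys. Rev. D 84 (2011).
\bibitem{Oh} R. Ohkawa, \emph{Functional equations of Nekrasov functions proposed by Ito, Maruyoshi, and Okuda}, Mosc. Math. J. 20 (2020).
\bibitem{SV} O. Schiffmann, E. Vasserot, \emph{Cherednik algebras, W-algebras and the equivariant cohomology of the moduli space of instantons on $\mathbb A^2$}, Publ. Math. IH\'ES 118 (2013).
\bibitem{Sl} W. Slofstra, \emph{A Brylinski filtration for affine Kac-Moody algebras}, Adv. Math. 229 (2012); arXiv:1012.2095.
\bibitem{SB} E. Sysoeva, A. Bykov, \emph{Recurrence relation for instanton partition function in $SU(N)$ gauge theory}, arXiv:2209.14949.
\bibitem{Wy} N. Wyllard, \emph{Coset conformal blocks and $N=2$ gauge theories}, arXiv:1109.4264.
\end{thebibliography}
\end{document}
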